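\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[margin=1.4in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\FMod}{FMod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\tw}{tw}
\newcommand{\FP}{\mathrm{FP}}

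\title[Infinite homology of framed mapping class groups]{Disjoint witnesses and the infinite homology of framed mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every framing of a surface of genus $g\ge 2$ with $n\ge 1$ punctures, the framed mapping class group virtually has infinite-dimensional rational homology in degree $3g-3+n$. Unless the framing is of spin type, the same holds for the group itself. Framed mapping class groups are therefore never of type $\FP_\infty$ and, unlike their admissible curve graphs, are never hierarchically hyperbolic. We deduce that no marked non-hyperelliptic stratum of abelian differentials is rationally acyclic. The homology is detected by reflections whose halves resemble the pairs of disjoint witnesses that Calderon and Russell used to obstruct Gromov hyperbolicity.
\end{abstract}

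\maketitle

\section{Introduction}

A \emph{framing} $\phi$ of a punctured surface $S=S_{g,n}$ is a trivialization of its tangent bundle, taken up to homotopy. Its stabilizer in the mapping class group $\Mod(S)$ is the \emph{framed mapping class group} $\FMod(S,\phi)$. These infinite-index subgroups are the monodromy groups of the non-hyperelliptic strata of abelian differentials of genus at least $5$ \cite{CS}. They are also the fundamental groups of aspherical moduli spaces of twisted $1$-forms \cite{ABW}.

A group is of \emph{type $\FP_k$} if the trivial module has a projective resolution that is finitely generated through degree $k$, and of \emph{type $\FP_\infty$} if this holds for all $k$. Mapping class groups are of type $\FP_\infty$, as is the fundamental group of any aspherical algebraic variety. This paper answers the following question, which to our knowledge was open.

\begin{question}\label{Q:main}
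Are framed mapping class groups of type $\FP_\infty$?
\end{question}

Several results point towards a positive answer. Calderon and Salter proved finite generation for the framings coming from strata of genus at least $5$ \cite{CS}. Randal-Williams proved homological stability for framed surfaces with boundary, and the stable homology is finitely generated in each degree \cite{RW}. Kontsevich and Zorich conjectured that strata are classifying spaces for some kind of mapping class group \cite{KZ}, and the framed groups are the natural candidates. Finally, Calderon and Russell showed that the curve graph of $\FMod(S,\phi)$ is hierarchically hyperbolic \cite{CR}, a property which, for a group, implies type $\FP_\infty$.

\subsection{Finiteness properties and strata}
The answer is nevertheless negative for every framing in every genus $g\geq 2$. A framing is of \emph{spin type} if it has odd winding number around every puncture. For a framing coming from an abelian differential, this means that all zeros have even order.

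\begin{maintheorem}\label{thm:A}
Let $\phi$ be any framing of $S=S_{g,n}$, where $g\ge 2$ and $n\ge 1$. Then $\FMod(S,\phi)$ has a subgroup $\Gamma$ of finite index such that
\[\dim H_{3g-3+n}(\Gamma;\QQ)=\infty.\]
If $\phi$ is not of spin type, we may take $\Gamma=\FMod(S,\phi)$. In all cases, $\FMod(S,\phi)$ is not of type $\FP_{3g-3+n}$.
\end{maintheorem}

In particular, the main theorem of \cite{CR} cannot be promoted from the graph to the group.

\begin{corollary}\label{cor:HHS}
For $g\ge 2$, the group $\FMod(S,\phi)$ is not hierarchically hyperbolic, automatic, or $\mathrm{CAT}(0)$. When it is finitely generated, it is not quasi-isometric to any hierarchically hyperbolic space.
\end{corollary}

Now let $\cH$ be a non-hyperelliptic component of a stratum of abelian differentials with $n$ labeled zeros. We forget the scale of the differential and view $\cH$ inside $\cM_{g,n}$. The horizontal direction of a differential frames the complement of its zeros. Given one such framing $\phi$, the \emph{marked stratum} $\cH_\phi$ consists of the points of Teichm\"uller space that lie over $\cH$ and induce $\phi$. For $g\ge 5$ it is a component of the preimage of $\cH$ \cite{CS}. The framed form of the Kontsevich--Zorich conjecture asserts that it is contractible.

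\begin{maintheorem}\label{thm:B}
For every non-hyperelliptic stratum component $\cH$, there is some $i<3g-3+n$ with $\widetilde H_i(\cH_\phi;\QQ)\neq 0$. Moreover, $\cH$ is not an orbifold $K(\pi,1)$ for any group commensurable with $\FMod(S,\phi)$.
\end{maintheorem}

Failures of the conjecture were already known. Wajnryb \cite{Waj} and Giannini \cite{Gia} found nontrivial monodromy kernels in low genus, and Chen, Huang, Qiu, and Yu have recently found strata that are not aspherical \cite{CHQY1,CHQY2}. Theorem \ref{thm:B} does not say which of these two things goes wrong for a given component, but it applies to all components at once.

Our argument also applies to other subgroups of $\Mod(S)$. Write $\overline S$ for the closed surface obtained by filling in the punctures.

\begin{maintheorem}\label{thm:C}
Each of the following groups has a subgroup of finite index with infinite-dimensional rational homology in degree $3g-3+n$.
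\begin{enumerate}
\item For $g\ge 2$, the pointwise stabilizer in $\Mod(S_{g,n})$ of a nonzero isotropic subgroup of $H_1(\overline S;\ZZ)$.
\item For $g\ge 3$ and $n=0$, any infinite-index subgroup of $\Mod(S)$ that is normal in the extended mapping class group and contains a nontrivial power of a nonseparating Dehn twist.
\end{enumerate}
\end{maintheorem}

The first item includes the stabilizer of a nonzero homology class. The second includes the normal closure of a large power of a nonseparating twist, which has infinite index by work of Funar \cite{Fun}.

\begin{remark}
The closest earlier results concern the Torelli group. Akita proved that its total rational homology is infinite-dimensional for $g\ge 7$ \cite{Aki}. Bestvina, Bux, and Margalit proved infinite generation in degree $3g-5$ \cite{BBM}, and Gaifullin did so in degrees $2g-3$ through $3g-6$ \cite{Gai}. Those proofs use the action of finite groups on Torelli space or the complex of cycles in a fixed homology class. A framed mapping class group fixes no nonzero class in $H_1(\overline S;\ZZ)$, and we use neither tool.
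\end{remark}

We do not determine the first degree in which finiteness fails. Nor do we know whether a proper subgroup is needed in Theorem \ref{thm:A} for framings of spin type.

\begin{question}
What is the largest $k$ for which $\FMod(S,\phi)$ is of type $\FP_k$? Is the virtual cohomological dimension of $\FMod(S,\phi)$ equal to $3g-3+n$?
\end{question}

\subsection{Outline of proof and paper}
Our construction resembles the following one from \cite{CR}. Cut $S$ along $g+1$ curves into two planar pieces. Framed change-of-coordinates lets one give these curves winding numbers so large that neither piece contains an admissible curve. The two pieces are then disjoint witnesses for the admissible curve graph. Calderon and Russell use one such pair to rule out Gromov hyperbolicity. They also stress that witnesses fall into infinitely many orbits, and they work around this by passing to objects on which all of $\Mod(S)$ acts.

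We show that these infinitely many orbits are visible in homology. When the two pieces are mirror images, the reflection exchanging them fixes a half-dimensional submanifold of Teichm\"uller space (Section \ref{sec:mirrors}). This submanifold defines a cohomology class, which we evaluate on a torus of Dehn twists (Section \ref{sec:homology}). This geometric step is carried out for the full mapping class group and makes no reference to the framing. Winding numbers enter in Section \ref{sec:witnesses}, where they place the tori inside $\FMod(S,\phi)$, distinguish the orbits of witnesses, and prevent intersections from cancelling. Section \ref{sec:further} proves Theorems \ref{thm:B} and \ref{thm:C}.

Using fixed sets of involutions as cycles, and removing cancellation in a finite cover, are ideas of Millson and Raghunathan \cite{MR}. Avramidi and Nguyen-Phan used a related intersection argument for flat tori in locally symmetric spaces \cite{AN}.

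\section{Surfaces, framings, and twist flows}\label{sec:background}

Throughout, $S=S_{g,n}$ is an oriented surface with $g\ge 2$, and $\xi=3g-3+n$. We allow $n=0$ when no framing is involved. Mapping classes fix each puncture, and $\Mod^\pm(S)$ is the group in which they may also reverse orientation. We write $T_c$ for the Dehn twist about a curve $c$, and $\langle\cdot,\cdot\rangle$ for algebraic intersection number.

A \emph{geometric symplectic basis} consists of oriented curves $a_1,b_1,\dots,a_g,b_g$ such that $a_j$ crosses $b_j$ once, positively, and there are no other intersections. The group $\Mod(S)$ acts transitively on such bases \cite[\S1.3]{FM}.

\subsection{Framings and witnesses}
A framing assigns a winding number $\phi(c)\in\ZZ$ to each oriented simple closed curve. Reversing $c$ changes the sign. A mapping class lies in $\FMod(S,\phi)$ exactly when it preserves all winding numbers \cite[\S2]{CR}. Let $\Delta_i$ be a small loop about the $i$th puncture, with the surface on its left.

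\begin{lemma}[Humphries--Johnson \cite{HJ}]\label{lem:HJ}
Let $\phi$ be a framing of $S$.
\begin{enumerate}
\item For oriented simple closed curves $a$ and $b$, we have $\phi(T_a(b))=\phi(b)+\langle b,a\rangle\phi(a)$.
\item If $U$ is a subsurface, then the winding numbers of its boundary curves and peripheral loops, oriented with $U$ on the left, sum to $\chi(U)$.
\end{enumerate}
\end{lemma}

A curve is \emph{admissible} if it is nonseparating and has winding number zero. By the first item, twists about admissible curves and about separating curves lie in $\FMod(S,\phi)$. A subsurface is a \emph{witness} if no admissible curve can be isotoped off it.

The following is a case of framed change-of-coordinates \cite[\S2.3]{CR}, which rests on Kawazumi's classification of framings \cite{Kaw}. The parity condition records the Arf invariant and is needed only in spin type.

\begin{lemma}\label{lem:coc}
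For each framing $\phi$ there is an $\varepsilon\in\{0,1\}$ with the following property. Whenever $w_1,\dots,w_g$ are integers with $\sum w_j\equiv\varepsilon \pmod 2$, there is a geometric symplectic basis with $\phi(a_j)=0$ and $\phi(b_j)=w_j$ for all $j$.
\end{lemma}

We will also use that the parity of a winding number is homological.

\begin{lemma}[Johnson \cite{Joh}]\label{lem:quad}
There is a function $q\colon H_1(S;\ZZ/2)\to\ZZ/2$ such that $q(x+y)=q(x)+q(y)+\langle x,y\rangle$ for all $x,y$, and $q([c])\equiv\phi(c)+1$ for every simple closed curve $c$.
\end{lemma}

\subsection{Twist flows}
The Teichm\"uller space $\cT$ of $S$ is a contractible manifold of dimension $2\xi$. The group $\Mod^\pm(S)$ acts on it smoothly and properly discontinuously, and $\Mod(S)$ preserves its orientation. A mapping class fixes $X\in\cT$ exactly when it is represented by an isometry of $X$.

Let $\tw_c^t$ be the Fenchel--Nielsen twist flow about a curve $c$, parametrized so that $\tw_c^1$ is the action of $T_c$. Flows about disjoint curves commute. If $h\in\Mod^\pm(S)$ reverses orientation, then
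\begin{equation}\label{eq:anti}
h\circ \tw_c^t\circ h^{-1}=\tw_{h(c)}^{-t}.
\end{equation}

For a pants decomposition $\alpha$, the lengths of its curves define a map $\ell_\alpha\colon\cT\to\RR_{>0}^\xi$. The twist flows about $\alpha$ make this a trivial principal $\RR^\xi$-bundle \cite[\S10.6]{FM}. Let $\Lambda_\alpha\cong\ZZ^\xi$ be the group generated by the twists about $\alpha$, and let $\Lambda_\alpha^m$ be its subgroup of $m$th powers. Let $\Stab(\alpha)\le\Mod(S)$ be the group fixing each unoriented curve of $\alpha$. It contains $\Lambda_\alpha$ with finite index.

\subsection{A subgroup of finite index}
Leininger and McReynolds proved that every solvable subgroup of $\Mod(S)$ is \emph{separable}, that is, an intersection of subgroups of finite index \cite{LM}.

\begin{lemma}\label{lem:G}
There is a torsion-free subgroup $G\le\Mod(S)$ of finite index, normal in $\Mod^\pm(S)$, which acts trivially on $H_1(\overline S;\ZZ/3)$ and satisfies $G\cap\Stab(\alpha)\le\Lambda_\alpha^6$ for every pants decomposition $\alpha$.
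\end{lemma}

\begin{proof}
The abelian group $\Lambda_\alpha^6$ is separable and has finite index in $\Stab(\alpha)$. Hence some finite-index subgroup of $\Mod(S)$ meets $\Stab(\alpha)$ in exactly $\Lambda_\alpha^6$. Choose one such subgroup for each of the finitely many topological types of $\alpha$. Intersect them with the kernel of the action on $H_1(\overline S;\ZZ/3)$, which is torsion-free, and let $G$ be the normal core of the result in $\Mod^\pm(S)$.
\end{proof}

We fix $G$ for the rest of the paper.

\section{Mirrors and their real loci}\label{sec:mirrors}

Let $W$ be a compact planar surface with boundary circles $b_0,\dots,b_g$, oriented with $W$ on the left. Mark points $p_1,\dots,p_n$ in order along $b_0$. We identify $\overline S$ with the double of $W$ and the punctures with the $p_i$. Let $r$ be the reflection exchanging $W$ with its second copy.

\begin{definition}
A \emph{mirror} is an element $\rho=frf^{-1}$ of $\Mod^\pm(S)$, where $f\in\Mod(S)$. Its \emph{ovals} are the circles $f(b_j)$, and its \emph{halves} are $f(W)$ and $fr(W)$. Its \emph{real locus} $N_\rho$ is its fixed set in $\cT$. A pants decomposition is \emph{symmetric} for $\rho$ if $\rho$ fixes each of its curves.
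\end{definition}

The next lemma shows that, up to isotopy, the ovals and the pair of halves depend only on $\rho$.

\begin{lemma}\label{lem:equivariant}
If $f\in\Mod(S)$ commutes with the mapping class of $r$, then $f$ is represented by a homeomorphism commuting with $r$.
\end{lemma}

\begin{proof}
Give $\overline S$ a complex structure for which $r$ is anticonformal. By Teichm\"uller's theorem, the class $f$ contains a unique quasiconformal map $u\colon S\to S$ of least dilatation. The map $rur$ lies in the same class and has the same dilatation, so $rur=u$.
\end{proof}

\subsection{Symmetric pants decompositions}\label{subsec:pants}
A system of arcs cutting $W$ into hexagons doubles to a symmetric pants decomposition for $r$. Here we count a marked point as a degenerate side.

We will mostly use the following \emph{standard} decomposition $\alpha_0$. Let $I$ be the segment of $b_0$ that starts at $p_1$ and runs to the next marked point, or all of $b_0$ if $n=0$. Choose disjoint arcs from $b_1,\dots,b_g$ to $I$, with endpoints in this order along $I$. Their doubles $a_1,\dots,a_g$, suitably oriented, form a geometric symplectic basis with $b_1,\dots,b_g$. A neighborhood of $a_j\cup b_j$ is a one-holed torus, and its boundary $s_j$ is the double of an arc with both ends on $I$.

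The complement of these tori is planar. We finish the decomposition with the doubled arcs that cut off the initial segments of the list
\begin{equation}\label{eq:list}
p_1,\ s_1,\dots,s_g,\ p_2,\dots,p_n,
\end{equation}
discarding peripheral and repeated curves. All curves of $\alpha_0$ other than the $a_j$ are separating.

When $n=0$ we need one more example. The sphere has a triangulation with $g+1$ vertices and no loops, so $W$ can be cut into hexagons by arcs joining distinct boundary circles. The double of such an arc crosses an oval once. Thus every mirror of a closed surface has a symmetric pants decomposition consisting of nonseparating curves.

\subsection{Real loci}

\begin{lemma}\label{lem:real}
If $\alpha$ is symmetric for a mirror $\rho$, then $N_\rho$ is the image of a smooth section of $\ell_\alpha$. In particular, it is a closed submanifold diffeomorphic to $\RR^\xi$, and it meets each fiber of $\ell_\alpha$ transversely in one point.
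\end{lemma}

\begin{proof}
Trivialize the principal bundle $\ell_\alpha$, giving coordinates $(l,t)\in\RR_{>0}^\xi\times\RR^\xi$. The mirror preserves $l$ and, by \eqref{eq:anti}, reverses each twist flow. It therefore acts by $(l,t)\mapsto(l,u(l)-t)$ for a smooth function $u$. Its fixed set is the graph $t=u(l)/2$.
\end{proof}

\begin{lemma}\label{lem:orient}
Let $f\in\Mod(S)$ commute with a mirror $\rho$. Then $f$ preserves the orientation of $N_\rho$ in each of the following cases:
\begin{enumerate}
\item $f$ preserves each half and each oval of $\rho$;
\item $f$ acts trivially on $H_1(\overline S;\ZZ/3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\rho=r$ and, by Lemma \ref{lem:equivariant}, that $f$ is a homeomorphism commuting with $r$.

In case (1), $f|_W$ preserves each boundary circle and fixes the marked points. It is therefore isotopic, fixing the marked points, to a product of Dehn twists about curves $c$ in the interior of $W$. Doubling the isotopy writes $f$ as a product of elements $(T_cT_{r(c)}^{-1})^{\pm1}$. By \eqref{eq:anti}, the flow $\tw_c^t\tw_{r(c)}^{-t}$ commutes with $r$. It restricts to an isotopy of $N_r$ from the identity to $T_cT_{r(c)}^{-1}$, which proves (1).

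In case (2), note that $f$ permutes the ovals. The classes $[b_1],\dots,[b_g]$ are independent modulo $3$, and $[b_0]$ is minus their sum. Since $g\ge2$, the $2g+2$ classes $\pm[b_j]$ are distinct modulo $3$. Thus $f$ preserves each oval with its orientation. It then preserves the half lying to their left, so (1) applies.
\end{proof}

\section{From intersections to homology}\label{sec:homology}

Fix a subgroup $\Gamma\le\Mod(S)$. We now give a criterion for $H_\xi(\Gamma;\QQ)$ to be infinite-dimensional.

\begin{definition}
A pants decomposition $\alpha$ is a \emph{$\Gamma$-cusp} if $\Gamma\cap\Lambda_\alpha$ has finite index in $\Lambda_\alpha$.

Suppose $\alpha$ is symmetric for a mirror $\rho$. The pair $(\rho,\alpha)$ is \emph{$\Gamma$-coherent} if the following holds: whenever $f\in\Gamma$ and $\alpha$ is symmetric for $f\rho f^{-1}$, there is a $\lambda\in\Lambda_\alpha$ such that $\lambda^{-1}f$ commutes with $\rho$ and preserves the orientation of $N_\rho$.
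\end{definition}

\begin{proposition}\label{prop:infinite}
Let $(\rho_k,\alpha_k)$, for $k\ge1$, be $\Gamma$-coherent pairs. Suppose each $\alpha_k$ is a $\Gamma$-cusp and no two of the $\rho_k$ are conjugate by an element of $\Gamma$. Then $H_\xi(\Gamma;\QQ)$ is infinite-dimensional.
\end{proposition}

\begin{proof}
Set $\Gamma_0=\Gamma\cap G$. This is a torsion-free normal subgroup of finite index in $\Gamma$, so $\cT/\Gamma_0$ is an oriented manifold and a $K(\Gamma_0,1)$.

\medskip
\noindent{\bf Step 1: a functional for each mirror.}
Let $(\rho,\alpha)$ be one of our pairs, and suppose $f\in\Gamma$ commutes with $\rho$. The element $\lambda$ given by coherence then also commutes with $\rho$. But $\rho$ conjugates every element of $\Lambda_\alpha$ to its inverse, so $\lambda=1$. Hence $f$ preserves the orientation of $N_\rho$.

Let $\cN$ be the disjoint union of the manifolds $N_{\rho'}$, as $\rho'$ ranges over the $\Gamma$-conjugates of $\rho$. By the previous paragraph, an orientation of $N_\rho$ extends to a $\Gamma$-invariant orientation of $\cN$. By proper discontinuity, only finitely many elements of $\Mod^\pm(S)$ have a fixed point in a given compact subset of $\cT$. Therefore $\cN/\Gamma_0\to\cT/\Gamma_0$ is a proper immersion of an oriented $\xi$-manifold without boundary.

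Intersection with this immersion is a linear functional on $H_\xi(\Gamma_0;\QQ)$. It is $\Gamma$-invariant, so it factors through the coinvariants $H_\xi(\Gamma_0;\QQ)_\Gamma=H_\xi(\Gamma;\QQ)$. Call the resulting functional $\omega_\rho$.

\medskip
\noindent{\bf Step 2: a torus for each cusp.}
For a $\Gamma$-cusp $\alpha$, choose a fiber $P_\alpha$ of $\ell_\alpha$ on which the lengths of the curves of $\alpha$ are distinct and less than $1$. Orient it. The quotient $P_\alpha/(\Gamma_0\cap\Lambda_\alpha)$ is a compact $\xi$-torus mapping to $\cT/\Gamma_0$. Let $[\alpha]\in H_\xi(\Gamma;\QQ)$ be its class.

Suppose a mirror $\rho'$ fixes a point $X\in P_\alpha$. By the collar lemma, distinct simple closed geodesics of length less than $1$ are disjoint. So the curves of $\alpha$ are the only such geodesics on $X$. The isometry representing $\rho'$ permutes them and preserves their lengths, so it fixes each one. Thus $\alpha$ is symmetric for $\rho'$, and by Lemma \ref{lem:real}, $N_{\rho'}$ meets $P_\alpha$ transversely and only at $X$.

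It follows that $\omega_\rho[\alpha]$ is a signed count of the $\Gamma$-conjugates of $\rho$ for which $\alpha$ is symmetric, taken up to conjugation by $\Gamma_0\cap\Lambda_\alpha$.

\medskip
\noindent{\bf Step 3: no cancellation.}
Let $(\rho,\alpha)$ be one of our pairs. The count defining $\omega_\rho[\alpha]$ has at least one term, given by $\rho$ itself. Consider any term $\rho'=f\rho f^{-1}$, and let $\lambda$ be given by coherence. Then $N_{\rho'}=f(N_\rho)=\lambda(N_\rho)$ as oriented manifolds. The map $\lambda$ preserves the orientation of $\cT$ and acts on $P_\alpha$ by a translation. So $N_{\rho'}$ and $N_\rho$ meet $P_\alpha$ with the same sign, and $\omega_\rho[\alpha]\ne0$.

\medskip
\noindent{\bf Step 4: independence.}
Only finitely many mirrors have a fixed point in a compact fundamental domain for $\Gamma_0\cap\Lambda_{\alpha_k}$ acting on $P_{\alpha_k}$. Since the $\rho_l$ are pairwise non-conjugate, for each $k$ we have $\omega_{\rho_l}[\alpha_k]=0$ for all but finitely many $l$. After passing to a subsequence, we may assume this vanishing holds whenever $l>k$. The matrix $(\omega_{\rho_l}[\alpha_k])$ is then triangular, with nonzero diagonal by Step 3. Hence the classes $[\alpha_k]$ are linearly independent.
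\end{proof}

For subgroups of $G$, coherence is automatic.

\begin{lemma}\label{lem:deep}
If $\alpha$ is symmetric for a mirror $\rho$, then $(\rho,\alpha)$ is $G$-coherent.
\end{lemma}

\begin{proof}
Let $f\in G$, and suppose $\alpha$ is symmetric for $\rho'=f\rho f^{-1}$. The element $\rho'\rho^{-1}=f\cdot\rho f^{-1}\rho^{-1}$ lies in $G$ by normality, and it fixes each curve of $\alpha$. By Lemma \ref{lem:G}, it equals $\lambda^2$ for some $\lambda\in\Lambda_\alpha^3$. Since $\rho$ inverts $\Lambda_\alpha$,
\[\lambda\rho\lambda^{-1}=\lambda^2\rho=\rho'.\]
So $\lambda^{-1}f$ commutes with $\rho$. Both $\lambda$ and $f$ act trivially on $H_1(\overline S;\ZZ/3)$, so Lemma \ref{lem:orient}(2) applies.
\end{proof}

Applying Proposition \ref{prop:infinite} to $\Gamma\cap G$ now gives our general criterion.

\begin{theorem}\label{thm:criterion}
Let $\Gamma\le\Mod(S)$. Suppose that the mirrors admitting a symmetric $\Gamma$-cusp fall into infinitely many $\Gamma$-conjugacy classes. Then $H_\xi(\Gamma\cap G;\QQ)$ is infinite-dimensional.
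\end{theorem}

\section{Witnesses for framed mapping class groups}\label{sec:witnesses}

Let $n\ge1$, fix a framing $\phi$, and write $F=\FMod(S,\phi)$. One oval of a mirror passes through the punctures. We call the other $g$ ovals \emph{closed}. They are curves on $S$, so they have winding numbers. If $\phi$ is not of spin type, we label the punctures so that $\phi(\Delta_1)$ is even.

\subsection{Infinitely many pairs of witnesses}
The next proposition parallels the construction of disjoint witnesses in the proof of \cite[Theorem A]{CR}. In addition to the witnesses, we keep track of a cusp.

\begin{proposition}\label{prop:witnesses}
For every $k\ge1$ there is an $f_k\in\Mod(S)$ such that the mirror $\rho_k=f_krf_k^{-1}$ and its symmetric pants decomposition $\alpha_k=f_k(\alpha_0)$ have the following properties.
\begin{enumerate}
\item Each $f_k(a_j)$ is admissible, and $\Lambda_{\alpha_k}\le F$.
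\item The numbers $\phi(f_k(b_1)),\dots,\phi(f_k(b_g))$ are distinct, and the smallest is $k$.
\item For large $k$, pushing the punctured oval to one side turns the halves of $\rho_k$ into a pair of disjoint witnesses.
\end{enumerate}
In particular, no two of the $\rho_k$ are conjugate by an element of $F$.
\end{proposition}

\begin{proof}
Choose integers $k=w_1<\dots<w_g$ whose sum has the parity required by Lemma \ref{lem:coc}. This is possible because $g\geq 2$. That lemma and ordinary change-of-coordinates give an $f_k$ with $\phi(f_k(a_j))=0$ and $\phi(f_k(b_j))=w_j$. This proves (2). Every curve of $\alpha_k$ is admissible or separating, which proves (1).

For (3), let $c$ be a nonseparating curve of $S$ lying in one of the two planar pieces. It cuts off from that piece a subsurface $U$ bounded by $c$ and a nonempty set of closed ovals. The subsurface $U$ lies on the same side of each of these ovals, so Lemma \ref{lem:HJ}(2) gives
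\[|\phi(c)|\ \ge\ k-g-n-\sum_i|\phi(\Delta_i)|.\]
For large $k$, neither piece contains an admissible curve, so both are witnesses.

Finally, the least absolute value of the winding number of a closed oval is invariant under conjugation by $F$. For $\rho_k$ it equals $k$.
\end{proof}

\subsection{Coherence for framings not of spin type}
When some puncture has even winding number, the framing itself prevents cancellation.

\begin{proposition}\label{prop:nonspin}
If $\phi$ is not of spin type, then each pair $(\rho_k,\alpha_k)$ is $F$-coherent.
\end{proposition}

\begin{proof}
Pulling $\phi$ back by $f_k$, we may assume the pair is $(r,\alpha_0)$. Then $\phi(a_j)=0$, and the numbers $w_j=\phi(b_j)$ are positive and distinct. Note that $n\ge2$, since for $n=1$ we have $\phi(\Delta_1)=1-2g$.

Let $f\in F$ be such that $\alpha_0$ is symmetric for $r'=frf^{-1}$, and set $W'=f(W)$. We will find $\lambda\in\Lambda_{\alpha_0}$ carrying $W$ to $W'$ and conjugating $r$ to $r'$. By taking geodesics in an $r'$-invariant hyperbolic metric and applying an isotopy, we may assume that the involution $r'$ preserves each curve of $\alpha_0$ as a set.

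\medskip
\noindent{\bf Hexagons.}
The closed ovals of $r'$ are nonseparating and have nonzero winding number, so no curve of $\alpha_0$ is an oval. An invariant curve must meet the fixed set, because $r'$ exchanges the two halves. Hence $r'$ acts on each curve of $\alpha_0$ as a reflection and preserves both of its sides.

It follows that $r'$ preserves each pair of pants and each of its three cuffs, where punctures count as cuffs. So $r'$ acts on each pair of pants as the reflection in three seams, and $W'$ meets it in a hexagon. The boundary orientation of this hexagon puts a cyclic order on the cuffs. We claim that these cyclic orders agree with the ones given by $W$.

\medskip
\noindent{\bf The tori.}
Consider the pair of pants inside the one-holed torus bounded by $s_j$. Its intersection with $W'$ closes up along an arc of $a_j$ to an annulus. One boundary circle of this annulus is a closed oval $b_j'$ crossing $a_j$ once. Orient $b_j'$ with $W'$ on its left.

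Up to orientation, $b_j'$ is the image of $b_j$ under a power of $T_{a_j}$. Since $a_j$ is admissible, $\phi(b_j')=\pm w_j$, with the plus sign exactly when $b_j'$ and $b_j$ cross $a_j$ in the same direction. As $f$ preserves $\phi$, every closed oval of $W'$ has positive winding number. So the directions agree, and the cyclic orders agree on this pair of pants.

\medskip
\noindent{\bf The punctures.}
The remaining pairs of pants form a chain running from $p_1$ to $p_n$. Each has one cuff leading back, one leading forward, and one more, which we call its \emph{leg}. By \eqref{eq:list}, the legs are $s_1,\dots,s_g,p_2,\dots,p_{n-1}$, in this order.

The punctured oval, oriented with $W'$ on its left, travels out from $p_1$ to $p_n$ along one side of the chain and returns along the other. The cyclic order on a pair of pants records whether its leg is visited on the way out or on the way back. For $W$, all legs are visited on the way out.

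Since $f$ fixes each puncture, the punctured oval of $W'$ visits $p_1,\dots,p_n$ in this cyclic order. So each of the legs $p_2,\dots,p_{n-1}$ is visited on the way out.

\medskip
\noindent{\bf The remaining legs.}
Let $I'=f(I)$ be the segment of the punctured oval from $p_1$ to $p_2$. For a closed oval $b$ of $r'$, let $A(b)\in H_1(S;\ZZ/2)$ be the class of the double of an arc in $W'$ from $b$ to $I'$.

This class does not depend on the arc. Indeed, two such arcs close up along $b$ and $I'$ to a cycle $z$ in $W'$ missing the punctures, and their doubles differ by $z+r'(z)$. But $z$ is homologous to a sum of closed ovals, and each of these is fixed by $r'$.

In particular, $A(f(b_i))=[f(a_i)]$ for each $i$. As $f(a_i)$ is admissible, Lemma \ref{lem:quad} gives $q(A(b))=1$ for every closed oval $b$.

Suppose that the leg $s_j$ were visited on the way back. Then the arc $a_j\cap W'$ would join $b_j'$ to the segment from $p_n$ to $p_1$. Sliding its endpoint across $p_1$ gives an arc ending on $I'$, so $A(b_j')=[a_j]+[\Delta_1]$. Since $\phi(a_j)$ and $\phi(\Delta_1)$ are both even, we would have
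\[q(A(b_j'))=q([a_j])+q([\Delta_1])=1+1=0.\]
This is a contradiction, and the claim is proved.

\medskip
\noindent{\bf Conclusion.}
By the claim, there are orientation-preserving homeomorphisms from the hexagons of $W$ to the corresponding hexagons of $W'$ that respect the cuffs. Choose them to agree along the arcs of $\alpha_0$, and extend by reflection. The result is a homeomorphism $\lambda$ with $\lambda(W)=W'$ and $\lambda r\lambda^{-1}=r'$. It preserves each pair of pants and each cuff, so its mapping class lies in $\Lambda_{\alpha_0}\le F$.

Now $\lambda^{-1}f$ commutes with $r$, preserves $W$, and preserves $\phi$. Since the $w_j$ are distinct, it preserves each oval. By Lemma \ref{lem:orient}(1), it preserves the orientation of $N_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:witnesses}, the mirrors $\rho_k$ are pairwise non-conjugate under $F$ and have symmetric $F$-cusps. So $H_\xi(F\cap G;\QQ)$ is infinite-dimensional by Theorem \ref{thm:criterion}. If $\phi$ is not of spin type, then Propositions \ref{prop:nonspin} and \ref{prop:infinite} show that $H_\xi(F;\QQ)$ is infinite-dimensional too. Type $\FP_\xi$ passes to subgroups of finite index and forces $H_\xi(\,\cdot\,;\QQ)$ to be finite-dimensional \cite[Chapter VIII]{Bro}. Thus $F$ is not of type $\FP_\xi$.
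\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:HHS}]
A finitely generated group with a bounded combing by quasigeodesics is of type $\FP_\infty$ \cite{Alo}, and the existence of such a combing is a quasi-isometry invariant. Automatic groups and $\mathrm{CAT}(0)$ groups have such combings. So does every hierarchically hyperbolic space, by work of Haettel, Hoda, and Petyt \cite{HHP}. Now apply Theorem \ref{thm:A}.
\end{proof}

\section{Strata and other subgroups}\label{sec:further}

\subsection{Marked strata}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Set $\Gamma=\FMod(S,\phi)\cap G$. A point of $\cT$ lying over $\cH$ determines its differential up to scale, and hence determines a framing. This framing is locally constant. So $\cH_\phi$ is open and closed in the preimage of $\cH$, and its stabilizer in $G$ is $\Gamma$. It follows that $\cH_\phi/\Gamma$ is a union of components of the preimage of $\cH$ in $\cT/G$. This preimage is a quasi-projective variety, so $\cH_\phi/\Gamma$ has finite-dimensional homology.

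Suppose that $\widetilde H_i(\cH_\phi;\QQ)=0$ for all $i<\xi$. In the spectral sequence
\[E^2_{s,t}=H_s(\Gamma;H_t(\cH_\phi;\QQ))\ \Longrightarrow\ H_{s+t}(\cH_\phi/\Gamma;\QQ),\]
every differential leaving position $(\xi,0)$ then vanishes. Hence $H_\xi(\cH_\phi/\Gamma;\QQ)$ surjects onto $H_\xi(\Gamma;\QQ)$. But we showed in the proof of Theorem \ref{thm:A} that the latter is infinite-dimensional, a contradiction.

If $\cH$ is an orbifold $K(\pi,1)$, then it is finitely covered by an aspherical quasi-projective variety, so $\pi$ is of type $\FP_\infty$. This property is a commensurability invariant, so the second assertion also follows from Theorem \ref{thm:A}.
\end{proof}

\subsection{Homology classes and powers of twists}

\begin{proof}[Proof of Theorem \ref{thm:C}]
In both cases we call the group $\Gamma$ and verify the hypothesis of Theorem \ref{thm:criterion}.

\medskip
\noindent{\bf Isotropic subgroups.}
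Choose a Lagrangian summand $L\le H_1(\overline S;\ZZ)$ containing the given subgroup, and choose a nonzero element $x$ of that subgroup. The group $\Mod(S)$ surjects onto the symplectic group. So for every basis of $L$ there is an $f\in\Mod(S)$ taking $[a_1],\dots,[a_g]$ to that basis.

Every curve of $f(\alpha_0)$ then has homology class in $L$, so the twist about it fixes $L$ pointwise. Thus $f(\alpha_0)$ is a symmetric $\Gamma$-cusp for $frf^{-1}$.

The maximum of $|\langle x,b\rangle|$ over the ovals $b$ of a mirror is invariant under conjugation by $\Gamma$. The numbers $\langle x,f(b_j)\rangle$, for $1\le j\le g$, are the coordinates of $x$ in the chosen basis. Since $g\ge2$, they are unbounded as the basis varies. So we obtain infinitely many conjugacy classes.

\medskip
\noindent{\bf Normal subgroups.}
By normality, $\Gamma$ contains a nontrivial power of every nonseparating twist. By \S\ref{subsec:pants}, every mirror therefore has a symmetric $\Gamma$-cusp. It remains to show that the mirrors form infinitely many $\Gamma$-conjugacy classes.

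Suppose not. The group $\Mod(S)$ permutes these classes, so a finite-index subgroup $K$ fixes each of them. In $\Mod^\pm(S)/\Gamma$, the image of $K$ then commutes with the image of every mirror.

Every nonseparating curve $a$ is fixed by some mirror $\rho$, and then
\[T_a^2=(T_a\rho T_a^{-1})\,\rho^{-1}\]
is a product of two mirrors. By a theorem of Humphries \cite{Hum}, the squares of nonseparating twists generate the level $2$ subgroup of $\Mod(S)$, which has finite index. Let $M$ be its image in $\Mod(S)/\Gamma$.

The image of $K$ centralizes $M$, so the center of $M$ has finite index in $M$. By Schur's theorem, $[M,M]$ is finite. The group $M$ is finitely generated and is generated by elements of finite order, so its abelianization is also finite. Hence $M$ is finite. This contradicts the assumption that $\Gamma$ has infinite index.
\end{proof}

\end{document}
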